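\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amscd}

\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\LL{{\mathbb L}}
\def\TT{{\mathbb T}}
\def\Aa{{\mathcal A}}
\def\Ga{{\mathcal G}}
\def\Na{{\mathcal N}}
\def\Oa{{\mathcal O}}
\def\Sa{{\mathcal S}}
\def\Ua{{\mathcal U}}
\def\bK{{\mathbf K}}
\def\bV{{\mathbf V}}
\def\bW{{\mathbf W}}
\def\Pic{{\rm Pic}}
\def\Vol{{\rm Vol}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\title[Fourier--Mukai transforms are analytic continuations]
{Fourier--Mukai transforms of toric Calabi--Yau threefolds are analytic continuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Borisov and Horja showed that the Fourier--Mukai functors of toric wall crossings act on $K$--theory as analytic continuations of GKZ hypergeometric functions. We prove a global form of their theorem, together with its converse, in dimension three. For every lattice polygon other than those of $\PP^2$, $\FF_0$ and $\FF_2$, consider the crepant toric resolutions of the associated singularity and the derived equivalences between them over the singularity. The maps they induce on $K$--theory are, up to sign, exactly the analytic continuations of GKZ solutions. Thus Kontsevich's conjecture, that the autoequivalences and the mirror monodromy give the same group, holds for these threefolds.
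\end{abstract}

\maketitle

\section{Introduction}

Let $N\cong\ZZ^3$ be a lattice with dual $M$, let $h\in M$ be primitive, and let $\Delta$ be a lattice polygon in the plane $h=1$. Write $\Aa$ for the set of all lattice points of $\Delta$, and $\LL\subset\ZZ^{\Aa}$ for the lattice of relations among them. The cone over $\Delta$ defines a Gorenstein toric singularity ${\rm Spec}\,R$. Each regular triangulation $\Sigma$ of $\Delta$ with vertices in $\Aa$ defines a crepant resolution of it by a toric Deligne--Mumford stack $\PP_\Sigma$ \cite{BCS}. The same data define the Gelfand--Kapranov--Zelevinsky (GKZ) system with parameter $\beta=0$,
$$
\prod_{l_v>0}\partial_{z_v}^{\,l_v}Z=\prod_{l_v<0}\partial_{z_v}^{-l_v}Z\quad(l\in\LL),
\qquad \sum_{v\in\Aa}v\,z_v\partial_{z_v}Z=0 .
$$
Its solutions form a local system of rank $\Vol(\Delta)$ on the complement $\Ua\subset\CC^{\Aa}$ of the principal $\Aa$--determinant \cite{GKZ}.

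Kontsevich conjectured that the autoequivalences of the derived category of a Calabi--Yau variety act on cohomology through the monodromy group of the mirror family (see \cite{H1} and the introduction of \cite{BH}). With this in view, Borisov and Horja \cite{BH} used $\Gamma$--series to define a map $MS_\Sigma$ from the dual of $K_0(\PP_\Sigma,\CC)$ to the GKZ solutions on a domain $U_\Sigma$. They proved that, along an edge of the secondary polytope, Kawamata's Fourier--Mukai functor \cite{Ka} corresponds to a Mellin--Barnes continuation.

Most later work, such as that of Halpern-Leistner and Sam \cite{HLS} and of \v{S}penko and Van den Bergh \cite{SV} in the quasi-symmetric case, also starts from a path and produces a functor. The other half of the conjecture requires control of \emph{every} autoequivalence. For K3 surfaces this control comes from the Torelli theorem and the theorem of Huybrechts, Macr\`i and Stellari \cite{HMS}; see also \cite{HLOY}. For toric Calabi--Yau surfaces it comes from the classification of autoequivalences by Ishii and Uehara \cite{IU}. We know of no such classification for a Calabi--Yau threefold containing a compact divisor. In fact this half of the conjecture fails, if taken literally, for the quintic. There the monodromy group is $\ZZ*\ZZ/5$ by Brav and Thomas \cite{BT}, whereas the twists in $\Oa_\ell$ and $\Oa_\ell(1)$, for a $(-1,-1)$--line $\ell$, act by transvections that generate $\ZZ^2$.

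We show that both halves hold for toric Calabi--Yau threefolds. Call $\Delta$ \emph{exceptional} if it is the polygon of the canonical bundle of $\PP^2$, $\FF_0$ or $\FF_2$. Our main result, theorem \ref{thm:main}, concerns any other polygon, any two regular triangulations $\Sigma_\pm$, and any linear map $F:K_0(\PP_{\Sigma_-},\CC)\to K_0(\PP_{\Sigma_+},\CC)$. It states that \emph{$F$ is induced by a derived equivalence over $R$ if and only if the diagram
$$
\begin{CD}
K_0(\PP_{\Sigma_+},\CC)^\vee @>{MS_{\Sigma_+}}>> {\mathcal Sol}(U_{\Sigma_+})\\
@V{\pm F^\vee}VV @VV{\text{continuation}}V\\
K_0(\PP_{\Sigma_-},\CC)^\vee @>{MS_{\Sigma_-}}>> {\mathcal Sol}(U_{\Sigma_-})
\end{CD}
$$
commutes for some sign and some path in $\Ua$.} The sign accounts for the shift functor. The result is a statement about $K$--theory and does not classify the functors themselves. Our method does not decide the three exceptional polygons.

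The proof compares both sides with an explicit group $G$ generated by line bundles and by twists along toric divisors. In section \ref{sec:k} we use Janssen's theory of vanishing lattices \cite{Ja} to reduce membership in $G$ to a question modulo $2$, as Beauville \cite{Be} did for projective hypersurfaces. The main new point is the way this question is answered for an arbitrary autoequivalence. We show in section \ref{sec:aut} that the autoequivalence can be made torus equivariant. Evaluating equivariant $K$--theory at an involution that negates the volume form turns the skew Euler form into an even symmetric form with the same reduction modulo $2$. This always gives an invariant quadratic form modulo $2$. For thin polygons, where $G$ is smaller, the symmetric form is semidefinite, and the autoequivalence is forced into a reflection group.

Sections \ref{sec:curve} and \ref{sec:vs} treat the mirror side, where the same symmetric forms arise from double covers branched along the mirror curve. We take from Cr\'etois and Lang \cite{CL} and Salter \cite{Sa} the use of Harnack ovals as vanishing cycles and of spin structures as constraints on monodromy. The match of integral structures in proposition \ref{prop:lattice} is a form of Hosono's conjecture, proved for toric threefolds by Fang, Liu, Yu and Zong \cite{FLYZ}. We derive it again because we need particular cycles.

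{\it Notation.} The set of interior points is $\Aa^\circ\subset\Aa$, and $g=|\Aa^\circ|$. An \emph{edge point} is a boundary point of $\Aa$ that is not a vertex of $\Delta$. We identify the lattice plane $h=1$ with $\ZZ^2$. A \emph{parity class} is one of its four classes modulo $2$. A bar over a lattice, or over a subset of one, denotes reduction modulo $2$. For an alternating form, $T_a(x)=x-\langle a,x\rangle a$. The symbol $\FF_2$ denotes the field with two elements, except when it names a surface.

\section{$K$--theory with compact supports}\label{sec:k}

\subsection{The lattice and the group}
Until theorem \ref{thm:main} we use a single triangulation. Give height $0$ to the interior points and height $1$ to the other points of $\Aa$. All these points lie on the lower convex hull, so a small perturbation of the heights gives a regular triangulation $\Sigma$ that uses all of $\Aa$. If $g\ge1$, the unperturbed convex function is less than $1$ in the interior of $\Delta$. In that case:
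\begin{quote}
$(*)$ every interior edge of $\Sigma$ has an endpoint in $\Aa^\circ$, and $\Sigma$ restricts to a triangulation of the convex hull of $\Aa^\circ$.
\end{quote}

Let $X=\PP_\Sigma$. It is a smooth variety, with torus $T$ and toric divisors $D_v$. Let $X_0$ be its fiber over the fixed point of ${\rm Spec}\,R$. Let $\bK$ be the $T$--equivariant Grothendieck group of $X$, and $\bV$ the one with supports in $X_0$. The Bia{\l}ynicki-Birula cells of a general cocharacter in the cone over $\Delta$ pave $X$, and the opposite cells pave $X_0$. The structure sheaves of their closures pair triangularly, with units on the diagonal. Hence $\bK$ and $\bV$ are free $\ZZ[M]$--modules of rank $\Vol(\Delta)$, in perfect duality under the equivariant Euler form $\chi$. The natural map $j:\bV\to\bK$ is injective, by the localization theorem.

Specializing $\bV$ at $1\in T$ gives the nonequivariant Grothendieck group $V$ with supports in $X_0$, whose dual is $K_0(X)$. The form $\langle a,b\rangle=\chi(a,b)$ on $V$ is alternating. Let $V_1\subset V$ be generated by the sheaves of dimension at most one. It is isotropic, and its quotient by the point class is identified with $\LL$ by $c\mapsto(D_v\cdot c)_v$.

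Write $[v,L]$ for the class of $\Oa_{D_v}\otimes L$. For $v\in\Aa^\circ$ we call these classes the \emph{generators}. If $g\geq1$ then $X_0$ is the union of the compact $D_v$, by $(*)$. Every line bundle on $D_v$ extends to $X$, so the generators span $V$, and their equivariant lifts span $\bV$. For $u\in\Aa^\circ$ and $c\in V_1$, Riemann--Roch gives
\begin{equation}\label{eq:rr}
\begin{split}
\chi([v,L],[u,L'])&=D_v\cdot D_u\cdot\big(L-\tfrac12D_v-L'+\tfrac12D_u\big),\\
\chi([v,L],c)&=-D_v\cdot c .
\end{split}
\end{equation}

Put $\epsilon(v)=0$ for $v\in2\ZZ^2$ and $\epsilon(v)=1$ otherwise, and let $E=\sum\epsilon(v)D_v$. For primitive $u\in\ZZ^2$ we have
\begin{equation}\label{eq:harnack}
\epsilon(v+u)\equiv\epsilon(v)+1+\det(v,u)\pmod 2 .
\end{equation}
So the coefficients of $E+D_v$ at $v$ and at its neighbors agree modulo $2$ with an affine function. We can therefore choose $L_v\in\Pic X$ with $2L_v-D_v-E$ trivial on $D_v$. Put $a_v=[v,L_v]$. By (\ref{eq:rr}), $\chi(a_v,a_u)=0$ for all $v\in\Aa$ and $u\in\Aa^\circ$. Moreover $V=V_1\oplus\bigoplus_{v\in\Aa^\circ}\ZZ a_v$.

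\begin{lemma}\label{lem:rank}
There is at most one nonempty set $I\subset\Aa^\circ$ such that $\sum_{v\in I}a_v$ lies in the radical of $\bar V$. Such a set contains every point of $\Aa$ congruent modulo $2$ to one of its elements. The form on $\bar V$ has rank $2g-2$ if $I$ exists, and $2g$ otherwise.
\end{lemma}

\begin{proof}
By (\ref{eq:rr}), the condition says that the indicator function of $I$ annihilates $\LL$ modulo $2$, that is, it is an affine function modulo $2$. It vanishes on the boundary points, which meet at least two parity classes. At most one nonzero affine function on $\FF_2^2$ does so. The rank follows because $V_1$ and the span of the $a_v$ are both isotropic.
\end{proof}

For $v\in\Aa^\circ$ the sheaf $\Oa_{D_v}\otimes L$ is spherical, and its twist \cite{ST} acts on $V$ by $T_{[v,L]}$. For an edge point $v$, the surface $D_v$ is flat and projective over a line in ${\rm Spec}\,R$, with fibers of arithmetic genus $0$. Let $F_v$ be the fiber over the origin. Pulling back from the line, tensoring by $L$ and pushing forward to $X$ is a spherical functor with cotwist a shift \cite{H2,AL}. Its twist $S_{v,L}$ acts on $V$ by
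\begin{equation}\label{eq:refl}
s_{v,L}(x)=x-\chi([v,L],x)\,[\Oa_{F_v}\otimes L].
\end{equation}
This map negates $[\Oa_{F_v}\otimes L]$, since $D_v\cdot F_v=-2$.

\begin{definition}
Let $G^\circ$ be the group generated by the transvections in the generators, and let $\Sa\subset V$ be the union of the $G^\circ$--orbits of the generators. Let $G$ be the group generated by $G^\circ$, the maps $s_{v,L}$ and $\Pic X$.
\end{definition}

\subsection{Specialization at involutions}
On $\bW=\bV\oplus\bK$ consider the unimodular sesquilinear form
$$
\lambda\big((a,x),(b,y)\big)=\chi(a,b)+\chi(x,b)+\chi(a,y).
$$
Its specialization at $1\in T$ is a unimodular alternating lattice $W\supset V$.

A parity class $p$, viewed in $N/2N$, defines an involution $\tau_p=p(-1)\in T$. Let $V_p\subset W_p$ be the specializations of $\bV\subset\bW$ at $\tau_p$. Serre duality reads $\lambda(y,x)=-e^{\kappa}\lambda(x,y)^*$, where $\kappa=\pm h$ and $*$ inverts the characters. Since $e^\kappa(\tau_p)=-1$, the form on $W_p$ is symmetric. It is also even. Indeed, $m\mapsto\kappa-m$ has no fixed point in $M$, and the terms of $\lambda(x,x)$ with exponents $m$ and $\kappa-m$ have the same value at $\tau_p$.

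Specialization at $\tau_p$ agrees modulo $2$ with specialization at $1$, so
$$
\bar W_p=\bar W,\qquad \bar V_p=\bar V .
$$
Half the norm on $W_p$ thus defines a quadratic refinement $q$ of the form on $\bar W$. (We fix any one $p$ for this purpose.) An equivariant lift of a generator has self-pairing $1-e^\kappa$, so it has norm $2$ in $V_p$. The reflection in it reduces to the transvection in the generator. In particular $q=1$ on $\bar\Sa$.

\begin{proposition}\label{prop:definite}
If the parity class $p$ does not meet $\Aa^\circ$, then $V_p$ is positive semidefinite. If it does not meet $\Aa$, then $V_p$ is positive definite and not unimodular.
\end{proposition}

\begin{proof}
In each affine chart, $\tau_p$ negates either one or three coordinates. Its fixed locus consists of the divisors $D_v$ with $v\in p$ and of isolated points. Compute the norm of $a\in V_p$ by the Lefschetz fixed point formula. An isolated point $x$ contributes ${\rm tr}(\tau_p\,|\,a_x)^2/8$. A fixed divisor $D_v$ is not compact, so the $\tau_p$--twisted Chern character of $a|_{D_v}$ has no term of degree zero. Its first term is a combination $c$ of compact curves, and $D_v$ contributes $-c^2/2$. The surface $D_v$ is proper over an affine surface or a line, so $c^2\leq0$.

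The cokernel of $V_p\to V_p^\vee$ is the specialization at $\tau_p$ of the equivariant Grothendieck group of $X\setminus X_0$. If $p$ does not meet $\Aa$, then $\tau_p$ has no fixed point there, and the cokernel is finite by the localization theorem. Restriction to the open orbit maps it onto $\ZZ/2$.
\end{proof}

\subsection{Reduction modulo two}
In this subsection, $g\geq1$ and $\Delta$ is not exceptional. We make $\Sa$ and $\bar\Sa$ into graphs by joining elements with pairing $\pm1$.

\begin{lemma}\label{lem:comp}
The graph $\Sa$ has at most two components. Each is stable under $G^\circ$ and has an edge. If there are two, then $g\geq2$ and, for adjacent $u,v\in\Aa^\circ$, the generators $[v,L]$ and $[u,L']$ lie in the same component exactly when their pairing is odd. In that case every generator has pairing $2$ with a generator of the other component.
\end{lemma}

\begin{proof}
Consider first the subgraph on the generators. If $g=1$, the pairing of $[v,L]$ and $[v,L']$ is $K_{D_v}\cdot(L-L')$. The toric weak del Pezzo surface $D_v$ is not $\PP^2$, $\FF_0$ or $\FF_2$, so it contains a $(-1)$--curve. Hence $K_{D_v}\cdot L$ takes all integer values, and the subgraph is connected.

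Let $g\geq2$, let $u,v\in\Aa^\circ$ be adjacent, and put $C=D_u\cap D_v$. The pairing of $[v,L]$ and $[u,L']$ is $C\cdot(L-L')$ plus a constant, and $C\cdot L'$ takes all integer values. So every $[v,L]$ is joined to some $[u,L']$. Also $[u,L']$ is connected to $[u,L'']$ whenever $C\cdot(L'-L'')$ is even. Since $\Aa^\circ$ is connected by edges of $\Sigma$, the subgraph has at most two components. If it has two, they are separated by the parity of the pairing, as stated.

The transvection in a generator permutes the components of $\Sa$. It fixes a generator in each component of the subgraph, namely itself and, if necessary, one with which it has pairing $0$. It therefore preserves each component of $\Sa$ that contains a generator, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:cases}
At least one of the following holds.

a) The graph $\bar\Sa$ is connected, and it consists of all the vectors outside the radical of $\bar V$ on which $q=1$.

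b) The graph $\bar\Sa$ is connected, some parity class does not meet $\Aa^\circ$, and either $\Aa^\circ$ is collinear or the form on $\bar V$ has rank at most $6$.

c) The graph $\bar\Sa$ has two components, some parity class does not meet $\Aa$, and $\Aa^\circ$ is collinear.
\end{proposition}

\begin{proof}
We use the following fact. If the triangles $vu_1u_2$ and $vu_2u_3$ of $\Sigma$ are adjacent, and $D_v\cap D_{u_2}$ has even self-intersection on $D_v$, then $u_1\equiv u_3$ modulo $2$. The two triangles then meet the same three parity classes.

Suppose that $\bar\Sa$ is disconnected, and let $u,v,C$ be as in the previous proof. Whenever $C\cdot(L'-L'')$ is odd, $[u,L']$ and $[u,L'']$ lie in different components, so $K_{D_u}\cdot(L'-L'')$ is even. Thus $K_{D_u}$ is divisible by $2$, and all curves on $D_u$ have even self-intersection. This holds for every $u\in\Aa^\circ$, so $\Aa$ meets only three parity classes, by $(*)$. Suppose that $uvv'$ is a triangle with all vertices in $\Aa^\circ$. Then $C$ and $C'=D_u\cap D_{v'}$ define the same partition of the classes $[u,L']$, so they are congruent modulo $2$ on $D_u$. This is impossible, since $C\cdot C$ is even and $C\cdot C'=1$. So $c)$ holds.

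Suppose that $\bar\Sa$ is connected and that $a)$ fails. By theorem \ref{thm:janssen} $ii)$, the elements of $\bar\Sa$ carry two-element labels, and the pairing of two elements is the size of the intersection of their labels modulo $2$. The labels of the $a_v$, $v\in\Aa^\circ$, are equal or disjoint. Elements with equal labels differ by a radical vector. By lemma \ref{lem:rank}, the labels of the $a_v$ are therefore distinct, except possibly for one pair $I$. No element of $\bar\Sa$ pairs oddly with three $a_v$ having distinct labels, and so none pairs oddly with four $a_v$.

Let $vu_1u_2$ and $vu_2u_3$ be adjacent triangles with all vertices in $\Aa^\circ$, and put $C_i=D_v\cap D_{u_i}$. The pairings of $[v,L_v\otimes L]$ with $a_{u_1},a_{u_2},a_{u_3},a_v$ are
$$
(L\cdot C_1,\ L\cdot C_2,\ L\cdot C_3,\ L\cdot K_{D_v}),
$$
and $L|_{D_v}$ is arbitrary. For $L|_{D_v}=C_2$ this is $(1,C_2^2,1,C_2^2)$ modulo $2$, so $C_2^2$ is even. It follows that $\Aa^\circ$ meets at most three parity classes. It also follows that $D_v\neq\PP^2$, so $C_1\cdot C_3=0$. If $C_1^2$ is odd, then $L|_{D_v}=C_1$ gives $(1,1,0,1)$. If it is even, then $L|_{D_v}=C_1+C_2$ gives $(1,1,1,0)$. So the pair $I$ exists and lies in $\{v,u_1,u_2,u_3\}$.

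If the convex hull of $\Aa^\circ$ contains three triangles, we can choose them to be $ox_0x_1$, $ox_1x_2$, $ox_2x_3$. Then $I\subset\{o,x_1,x_2\}$, while $x_0\equiv x_2$ and $x_1\equiv x_3$. This contradicts lemma \ref{lem:rank}. So either $\Aa^\circ$ is collinear, or $g=3$, or $g=4$ and $I$ exists. In each case $b)$ holds.
\end{proof}

Let $\Ga$ be the group of isometries $\gamma$ of $W$ with $(\gamma-1)W\subset V$. Let $\tilde G\subset\Ga$ be the subgroup generated by the transvections of $W$ in the elements of $\Sa$.

\begin{proposition}\label{prop:cong}
If $\gamma\in\Ga$ is congruent modulo $2$ to an element of $\tilde G$, then $\gamma|_V\in G^\circ$.
\end{proposition}

\begin{proof}
An element $\gamma\in\Ga$ is the identity on $V^\perp$, so $\gamma-1$ lies in ${\rm Hom}(W/V^\perp,V)=V\otimes V$. Let $\Ga(m)$ consist of the elements congruent to $1$ modulo $m$. We must show that $\Ga(2)$ restricts into $G^\circ$.

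We begin with $\Ga(8)$. By lemma \ref{lem:comp}, a component of $\Sa$ spans a vanishing lattice $V'$ with $2V\subset V'\subset V$. Let $\gamma=1+8\psi\in\Ga(8)$. It preserves $V'$. For $x\in(V')^\vee$ we have $2x\in V^\vee$, so $x\circ(\gamma-1)=\langle4b,-\rangle$ for some $b\in V$. Since $4b\in2V'$, theorem \ref{thm:janssen} $i)$ gives $\gamma|_V\in G^\circ$.

For $m=2,4$, the map $1+m\psi\mapsto\bar\psi$ embeds $\Ga(m)/\Ga(2m)$ in the space of symmetric tensors in $\bar V\otimes\bar V$. It suffices to show that $\tilde G\cap\Ga(m)$ maps onto this space. The space is spanned by the tensors $s\otimes s$ and $s\cdot s'=s\otimes s'+s'\otimes s$, with $s,s'\in\bar\Sa$. The powers $T_s^m$ give $s\otimes s$.

If $s$ and $s'$ are joined, then $s+s'\in\bar\Sa$, and we obtain $s\cdot s'$. If they lie in one component and are not joined, then they have a common neighbor $b$. Indeed, a shortest path with more than two edges could be shortened by replacing two consecutive inner vertices by their sum. Now $s'=b+(b+s')$ is a sum of two neighbors of $s$, and we again obtain $s\cdot s'$.

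Finally, suppose that $\bar\Sa$ has two components. Choose generators $s,s'$ in different components with pairing $2$. Then $T_{s'}s=s\pm2s'$ lies in $\Sa$, and
$$
T_{s\pm2s'}T_s^{-1}=1+2\psi,\qquad \bar\psi=s\cdot s' .
$$
Since $\bar\psi^2=0$, the square of this element gives the same tensor for $m=4$. The two components of $\bar\Sa$ are orthogonal, so $\tilde G$ is transitive on their product. Conjugation gives all the remaining tensors.
\end{proof}

\section{Analytic Continuation and the Mirror Curve}\label{sec:curve}

For $a\in V\otimes\CC$, let $Z_a=MS_\Sigma(\chi(-,a))$ be the solution defined in corollary 3.8 of \cite{BH}. Its $\Gamma$--series converges, for all values of the arguments $\arg z_v$, when $(-\log|z_v|)_v$ lies deep in the cone of $\Sigma$ in the secondary fan. We call this part of $\Ua$ the large radius region. The loops obtained by rotating the arguments act on $V$ through $\Pic X$, and give all of it. The term $l=0$ of the series shows that
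\begin{equation}\label{eq:asym}
Z_a=\int_Xe^{-B}\,{\rm ch}(a)\Big(1+\frac{c_2(X)}{24}\Big)+o(1),\qquad
B=\frac1{2\pi i}\sum_v(\log z_v)D_v ,
\end{equation}
as $(-\log|z_v|)_v$ tends to infinity along a ray in the open cone. The cohomology of $X$ is generated by divisors, so these asymptotics determine $a$. Hence $a\mapsto Z_a$ is an isomorphism onto the solution space. Let $G_{\rm mon}\subset GL(V\otimes\CC)$ be the image of $\pi_1(\Ua)$.

Let $f=\sum z_vx^v$, and let $C$ be the curve $f=0$ in $\TT=(\CC^*)^2$. The pairs $(\TT,C)$ form a locally trivial family over $\Ua$. Put $H=H_2(\TT,C;\ZZ)$. By Batyrev \cite{Bat} and Stienstra \cite{St} (see also \cite{KM}), the periods of
$$
(2\pi i)^{-2}\,d\log x_1\wedge d\log x_2
$$
identify $H\otimes\CC$ with the solution space, and so with $V\otimes\CC$. We give $H$ the intersection form of the boundaries on $C$.

In the large radius region, $C$ is glued from pairs of pants, one for each triangle of $\Sigma$, with one neck $\alpha_{uv}$ for each edge $uv$ \cite{Mi}. Take the base point with $\arg z_v=\pi\epsilon(v)$. By (\ref{eq:harnack}), for each $v$ there is a quadrant of the real torus in which the monomial $z_vx^v$ has sign opposite to all its neighbors. In this quadrant the real curve has a component $c_v$ that follows, in logarithmic coordinates, the boundary of the region $\Pi_v$ where that monomial is largest. The curves $c_v$ are disjoint. Each $c_v$ crosses the necks $\alpha_{uv}$ once and misses the other necks.

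For $v\in\Aa^\circ$, the oval $c_v$ bounds a real disc, which defines a class $\gamma_v\in H$. For an edge point $v$, the arc $c_v$ joins two punctures. They correspond to consecutive roots of the part of $f$ supported on that edge of $\Delta$.

\begin{proposition}\label{prop:lattice}
i) For $v\in\Aa^\circ$, we have $\gamma_v=a_v$.

ii) If $v$ is not a vertex of $\Delta$, intersection with $c_v$ is the functional $\pm\chi(a_v,-)$.

iii) If $g\geq1$, then $H=V$, and the intersection form is $\pm\chi$.
\end{proposition}

\begin{proof}
$i)$ Put $J=\sum\log|z_u|\,D_u$, and let $k$ be the number of neighbors of $v$. The polygon $\Pi_v$ has area $J^2\cdot D_v/2$. Up to $o(1)$, the disc $\gamma_v$ is obtained from it by removing, at each of its $k$ unimodular corners, a region of area
$$
\int_0^\infty-\log(1-e^{-t})\,dt=\frac{\pi^2}6
$$
(compare \cite{AGIS}). So its period is $J^2\cdot D_v/(2(2\pi i)^2)+k/24+o(1)$. Now ${\rm ch}(a_v)=e^{L_v-D_v/2}(D_v+D_v^3/24)$ and $B=E/2+J/(2\pi i)$, while $D_v^3+c_2(X)\cdot D_v=k$. Hence (\ref{eq:asym}) gives the same expression for $Z_{a_v}$.

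$ii)$ Let $H'\subset H$ consist of the classes whose boundary is a combination of necks. The ovals form a basis of $H_1(C)$ modulo the necks, so $H=H'\oplus\bigoplus\ZZ\gamma_v$. The relations among the necks come from the triangles. So $\alpha_{uv}\mapsto e_u-e_v$ identifies their span with the vectors of sum zero in $\ZZ^{\Aa}$. The class of $\alpha_{uv}$ in $H_1(\TT)$ is $u-v$ turned through a right angle. Therefore the quotient of $H'$ by the class of the compact torus is $\LL$. The compact torus has period $\pm1$, so it is the point class up to sign.

Applied to the period of $y$, the operator $z_w\partial_{z_w}$ gives $\pm(2\pi i)^{-2}\int_{\partial y}\omega_w$, where
$$
\omega_w={\rm Res}\,\big(z_wx^wf^{-1}\,d\log x_1\wedge d\log x_2\big).
$$
The vector of integrals of the forms $\omega_w$ over $\alpha_{uv}$ tends to $2\pi i(e_u-e_v)$. Comparing with (\ref{eq:asym}), we find that $H'\otimes\CC=V_1\otimes\CC$, and that the two maps from this space to $\LL\otimes\CC$ agree up to sign.

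Intersection with $c_v$ vanishes on the $\gamma_u$. It is $\pm1$ on the necks at $v$ and $0$ on the others. Removing $v$ does not disconnect the edges of $\Sigma$, so on $\LL$ it is $l\mapsto\pm l_v$. By (\ref{eq:rr}), this proves $ii)$.

$iii)$ The lattice $H$ is stable under $\Pic X$ and contains the $a_v$, $v\in\Aa^\circ$. So it contains $V$. Then $V_1\subset H'$, and equality holds because both are extensions of $\LL$ by the point class. Hence $H=V$. Both forms vanish on $V_1$, and by $ii)$ they agree on $a_v$ up to a sign. Both are invariant under $\Pic X$. Computing the pairing of $a_u$ with $a_v\otimes L$ in two ways shows that adjacent $u$ and $v$ have the same sign.
\end{proof}

The complement of $\Ua$ consists of the hyperplanes $z_v=0$ for the vertices $v$ of $\Delta$, the discriminants of the edges of $\Delta$, and the irreducible discriminant of $\Aa$ \cite[chapter 10]{GKZ}. When the last is a hypersurface, its general point is a curve with one node. A path to such a point determines a vanishing disc. Let $\Na\subset H$ be the set of classes of these discs, with both orientations. Up to sign it is a single orbit of $G_{\rm mon}$.

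\begin{proposition}\label{prop:mon}
We have $\Sa\subset\Na$. The group $G_{\rm mon}$ is generated by $G$ and the transvections $T_\nu$, $\nu\in\Na$.
\end{proposition}

\begin{proof}
Fix a point $v$ that is not a vertex of $\Delta$. The monomials not adjacent to $v$ are negligible along $c_v$, so we may rotate their coefficients while following $c_v$. After also changing the signs of $x_1$, $x_2$ and $f$, we may assume that $z_v<0$, that all other coefficients are positive, and that $c_v$ lies in the positive quadrant. There $x^{-v}f$ is a strictly convex function of $\log x$, and $c_v$ is its zero set. Now increase $z_v$, perturbing the path slightly to avoid other branches of the discriminants.

If $v\in\Aa^\circ$, the disc $\gamma_v$ shrinks to a nondegenerate minimum. So $a_v\in\Na$. The set $\Na$ is stable under $\Pic X$ and, by the Picard--Lefschetz formula, under its own transvections. Hence $\Sa\subset\Na$.

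If $v$ is an edge point, the two ends of $c_v$ collide. At that moment the curve is smooth at the point of collision and simply tangent to the toric boundary. The monodromy is the half twist along $c_v$. It acts by $y\mapsto y\pm(c_v\cdot\partial y)\phi$ and negates $\phi$, where $\phi$ is the annulus joining small circles around the two punctures. Let $v',v''$ be the neighbors of $v$ on the boundary. The period of $\phi$ is $\pm(2\pi i)^{-1}$ times the logarithm of the ratio of the two roots, that is,
$$
\pm\frac1{2\pi i}\log\Big|\frac{z_v^2}{z_{v'}z_{v''}}\Big|+o(1).
$$
By (\ref{eq:asym}), $\phi=\pm[\Oa_{F_v}\otimes L_v]$. By proposition \ref{prop:lattice} $ii)$ and (\ref{eq:refl}), the monodromy is $s_{v,L_v}$. Conjugating by $\Pic X$, we conclude that $G\subset G_{\rm mon}$.

Let $\Ua'\supset\Ua$ be the complement of the vertex hyperplanes and the edge discriminants only. The kernel of $\pi_1(\Ua)\to\pi_1(\Ua')$ acts through the group generated by the $T_\nu$. It remains to see that the rotations and the half twists above generate $\pi_1(\Ua')$. For one edge, the space of polynomials with nonzero extreme coefficients and distinct roots is the product of $\CC^*$ and a configuration space of $\CC^*$. Its fundamental group is generated by the rotations and by the half twists of consecutive roots. It is a fiber bundle over the torus of extreme coefficients, and the fundamental group of the fiber is the normal closure of the half twists. Finally, $\Ua'$ is the product of $\CC^g$ and the fiber product of these bundles over the vertex coefficients. So our loops generate a subgroup that maps onto the fundamental group of the base and contains that of the fiber.
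\end{proof}

\section{Autoequivalences and the Torus Action}\label{sec:aut}

By a derived equivalence \emph{over $R$} we mean an equivalence of the $R$--linear dg enhancements of the bounded derived categories of coherent sheaves. Line bundles, the twists of section \ref{sec:k} and Kawamata's functors are examples. Such equivalences admit base change. An autoequivalence of ${\rm D}^b(X)$ over $R$ is a Fourier--Mukai transform \cite{To} whose kernel is supported on $X\times_{{\rm Spec}\,R}X$. So it acts on $V$. Let $G_{\rm aut}\subset GL(V)$ be the group of these actions.

We say that a functor \emph{preserves points} if it takes skyscraper sheaves to shifts of skyscraper sheaves. In a family of kernels, the condition that the image of $\Oa_x$ be a shifted skyscraper is open in $x$ and the parameter. An autoequivalence that preserves points is composed of an automorphism, a line bundle and a shift (see \cite[section 2]{IU}). For an autoequivalence over $R$ the automorphism is trivial.

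\begin{proposition}\label{prop:boundary}
Let $\Phi$ be an autoequivalence of ${\rm D}^b(X)$ over $R$. After composition with twists $S_{v,L}^{\pm1}$, a line bundle and a shift, $\Phi$ restricts to the identity on $X\setminus X_0$.
\end{proposition}

\begin{proof}
The variety $X\setminus X_0$ is covered by open sets $Y_e\times\CC^*$, one for each edge $e$ of $\Delta$. Here $Y_e$ is the minimal resolution of the $A_{\ell-1}$ singularity, and $\ell$ is the lattice length of $e$. These sets are preimages of affine open subsets of ${\rm Spec}\,R$. The twists $S_{v,L}$ with $v\in e$ are trivial on the other open sets. On $Y_e\times\CC^*$ they give the twists of $Y_e$ in all line bundles on the $(-2)$--curves, constantly along $\CC^*$. Let $\mathcal B$ be the group they generate.

For $c\in\CC^*$, base change gives an autoequivalence $\Phi_c$ of ${\rm D}^b(Y_e)$. It preserves the points outside the $(-2)$--curves, where the resolution is an isomorphism. Since these curves are compact, the set of $c$ for which $\Phi_c$ preserves points is Zariski open. The Key Proposition of Ishii and Uehara \cite{IU} states that, for any autoequivalence of the category supported on the $(-2)$--curves, there is $\Psi\in\mathcal B$ whose composition with it preserves points. So we may assume that $\Phi_1$ preserves points.

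For any other $c$, choose $\Psi\in\mathcal B$ such that $\Psi\Phi_c$ preserves points. For general $c'$, both $\Phi_{c'}$ and $\Psi\Phi_{c'}$ preserve points. Hence so does $\Psi$, and therefore so does $\Phi_c$. After doing this for each edge, $\Phi$ preserves the points of $X\setminus X_0$. It is then given there by a shift and a line bundle, and the line bundle extends to $X$.
\end{proof}

\begin{proposition}\label{prop:equiv}
Suppose that $\Phi$ restricts to the identity on $X\setminus X_0$. Then its kernel has a $T$--equivariant structure, and its action on $\bV$ extends to an isometry $\tilde\Phi$ of $\bW$ with $(\tilde\Phi-1)\bW\subset\bV$.
\end{proposition}

\begin{proof}
Let $P$ be the kernel. The functors $Q_t=\Phi^{-1}t^*\Phi\,t_*$, $t\in T$, form an algebraic family, and they are trivial on $X\setminus X_0$. Since $X_0$ is proper, the set $T'$ of those $t$ for which $Q_t$ preserves points is open in $T$, and so it is connected. On $T'$ the family consists of line bundles. They are all trivial, because $\Pic X$ is discrete and $Q_1$ is the identity. So $T'$ is the stabilizer of the isomorphism class of $P$. It is an open subgroup, and hence $T'=T$.

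The whole family is now given by a line bundle on $T\times X$. This bundle is trivial, since $\Pic(T\times X)=\Pic X$. So the pullbacks of $P$ to $T\times X\times X$ by the diagonal action and by the projection are isomorphic. Normalize the isomorphism to be the identity at $t=1$. The failure of the cocycle condition is an automorphism of an invertible kernel, and so a unit on $T\times T\times X$. Such a unit is a constant multiple of a character of $T\times T$. It is trivial on $T\times1$ and on $1\times T$, so it equals $1$. The kernel $P$ has no negative self-extensions, even locally. It therefore descends to an equivariant complex \cite[3.2.4]{BBD}. After a twist by a character, it is equivariantly the identity on $X\setminus X_0$.

The equivariant functor is an equivalence, so it preserves $\chi$. It acts trivially on $\bK/j\bV$, which is the equivariant Grothendieck group of $X\setminus X_0$. Since $j$ is injective, there is a $\ZZ[M]$--linear map $\varphi:\bK\to\bV$ such that $\Phi=1+j\varphi$ on $\bK$ and $\Phi=1+\varphi j$ on $\bV$. Define
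$$
\tilde\Phi(a,x)=\big(a+\varphi(ja+x),\,x\big).
$$
This map is an isometry on $\bV$. It fixes the submodule $\{(a,-ja)\}$, which is orthogonal to $\bV$. These two submodules span $\bW$ over the fraction field of $\ZZ[M]$, so $\tilde\Phi$ is an isometry.
\end{proof}

\begin{theorem}\label{thm:aut}
If $\Delta$ is not exceptional, then $G_{\rm aut}=\pm G$.
\end{theorem}

\begin{proof}
The group $\pm G$ is contained in $G_{\rm aut}$ by its definition. For the converse, proposition \ref{prop:boundary} allows us to take $\Phi$ as in proposition \ref{prop:equiv}. If $g=0$, the Euler form on $V$ is zero. Then $j$ specializes to zero, and $\Phi=1+\varphi j$ is the identity on $V$.

Let $g\geq1$. The specialization $\tilde\Phi_1$ of $\tilde\Phi$ at $1$ lies in $\Ga$. For each parity class $p$, the specialization $\tilde\Phi_p$ is an isometry of $W_p$ with $(\tilde\Phi_p-1)W_p\subset V_p$. It has the same reduction modulo $2$ as $\tilde\Phi_1$. By proposition \ref{prop:cong}, it suffices to write this reduction as a product of transvections in elements of $\bar\Sa$.

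Let $\Psi_p\subset V_p$ be obtained from the lifts of the generators by closing under their reflections. This set spans $V_p$, consists of vectors of norm $2$, and reduces onto $\bar\Sa$. In a semidefinite lattice, an odd pairing between vectors of norm $2$ equals $\pm1$. We distinguish three cases.

Suppose that $\bar\Sa$ is connected and that some $p$ does not meet $\Aa^\circ$. Then $V_p$ is semidefinite by proposition \ref{prop:definite}, and $\Psi_p$ is connected. By lemma \ref{lem:refl} $ii)$, $\tilde\Phi_p$ is a product of reflections in $\Psi_p$.

Suppose that $\bar\Sa$ is disconnected. By proposition \ref{prop:cases} we can choose $p$ disjoint from $\Aa$, so that $V_p$ is definite and not unimodular. The two components of $\Psi_p$ pair evenly, and they are therefore orthogonal. Lemma \ref{lem:refl} $iii)$ gives the same conclusion.

In the remaining case $\Aa^\circ$ meets all four parity classes. Then case $a)$ of proposition \ref{prop:cases} holds. Also $g\geq4$, so the form on $\bar V$ has rank at least $6$. The reduction of $\tilde\Phi_p$ preserves $q$, and lemma \ref{lem:mod2} applies.
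\end{proof}

\section{Autoequivalences vs. Monodromy}\label{sec:vs}

\begin{proposition}\label{prop:vanishing}
If $g\geq1$ and $\Delta$ is not exceptional, then $\bar\Na=\bar\Sa$.
\end{proposition}

\begin{proof}
We know that $\Sa\subset\Na$. Since $\Na$ is a single orbit up to sign, none of its elements reduces into the radical of $\bar V$. For a vertex $w$ of $\Delta$, the form $\omega_w$ has no zeros on $C$ and varies continuously over $\Ua$. It defines a spin structure, and hence \cite{Jo} a quadratic refinement $q'$ on $\bar V$ that is invariant under monodromy. Invariance under $T_\nu$ forces $q'(\nu)=1$ for $\nu\in\Na$. Since $\bar\Sa$ spans $\bar V$, we get $q'=q$. This settles case $a)$ of proposition \ref{prop:cases}.

In cases $b)$ and $c)$, let $p\in\ZZ^2$ represent the parity class given there. Consider the smooth affine surface
$$
S=\{y^2=x^{-p}f(x)\}\subset\TT\times\CC .
$$
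The preimage of a vanishing disc is a vanishing sphere. Let $\Lambda\subset H_2(S;\ZZ)$ be the span of these spheres, with the negative of the intersection form. Each sphere has norm $2$, and the corresponding monodromy is the reflection in it.

\emph{Step 1: $\bar\Lambda=\bar V$.} The transfer $H_2(\TT,C;\FF_2)\to H_2(S;\FF_2)$ is injective, by the Smith sequence and the vanishing of $H_3(\TT,C;\FF_2)$. So there is a map $\Lambda\to\bar V$ that takes each sphere to its disc. It is surjective because $\Sa\subset\Na$. The spheres are anti-invariant under $y\mapsto-y$. The complex of anti-invariant chains on $S$ reduces modulo $2$ to the chain complex of $(\TT,C)$, so ${\rm rk}\,\Lambda\leq\dim\bar V$. As $H_2(S;\ZZ)$ is torsion free, it follows that $\bar\Lambda=\bar V$. This identification takes reflections to transvections, so it respects the forms.

\emph{Step 2: $\Lambda$ is positive semidefinite, and definite in case $c)$.} The interior lattice points of the Newton polytope of $y^2-x^{-p}f$ correspond to the points of $\Aa^\circ$ congruent to $p$. There are none. By \cite{Kh}, a smooth compactification of $S$ has geometric genus $0$, so its intersection form has exactly one positive direction. Since $S$ is affine, the boundary supports a divisor of positive self-intersection. This divisor is orthogonal to $H_2(S)$, which gives semidefiniteness.

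In case $c)$, consider the local system of $(x^{-p}f)^{1/2}$ on $\TT\setminus C$ and its derived direct image on the toric surface of $\Delta$. Its monodromy around $C$ is $-1$. The same holds around each boundary divisor, since otherwise one of two consecutive lattice points of that edge would be congruent to $p$. Near the fixed point of a vertex $v$, it is the local system of $x^{(v-p)/2}$ on a torus, which is nontrivial. So the direct image equals the extension by zero. The form on the anti-invariant rational homology of $S$ is therefore nondegenerate, and hence definite.

\emph{Step 3: comparison of root lattices.} Let $\Psi$ be the set of vanishing spheres that reduce into $\bar\Sa$. It is closed under its own reflections, and its components correspond to those of $\bar\Sa$. By step 1, its span $\Lambda'$ has finite odd index $m$ in $\Lambda$. Dividing by the radicals, we get an inclusion $Q'\subset Q$ of ADE root lattices, of odd index. We claim that $Q'=Q$. By the Borel--de Siebenthal classification, a proper inclusion of odd index requires $Q$ to have a component of type $E$. If $Q'$ is irreducible, it must be $A_8\subset E_8$.

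In case $b)$ with rank at most $6$, the lattice $Q'$ is irreducible and $Q\neq E_8$, so the claim holds. Otherwise $\Aa^\circ$ is collinear. Suppose that $Q$ contains $E_6$. Every root of $Q$ comes from a vanishing sphere, because these spheres span $Q$ and are closed under reflections. So the compactified curve $\hat C$ has six vanishing cycles that intersect modulo $2$ according to the diagram $E_6$. They are independent modulo $2$, and so $g\geq3$.

The canonical map of $\hat C$ is given by the monomials of $\Aa^\circ$ \cite{Kh}, so $\hat C$ is hyperelliptic. The monodromy acts on $H_1(\hat C;\FF_2)$ by permuting the Weierstrass points, and the only permutations that act as transvections are the transpositions. Thus each of the six cycles is represented by a pair of Weierstrass points. The pair at the trivalent node would meet three disjoint pairs, which is impossible. This proves the claim.

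\emph{Step 4.} Let $\sigma$ be a vanishing sphere. In case $c)$ we have $\Lambda'=\Lambda$, so $\sigma$ is a root of one of the two orthogonal components of $\Lambda'$. It lies in $\Psi$ by lemma \ref{lem:refl} $i)$. In case $b)$, write $\sigma=x+r$ with $x\in\Lambda'$ and $r$ in the radical. Then $x+mr$ is a vector of norm $2$ in $\Lambda'$, so it lies in $\Psi$ by the same lemma. It is congruent to $\sigma$ modulo $2$.
\end{proof}

\begin{theorem}\label{thm:groups}
If $\Delta$ is not exceptional, then $G_{\rm mon}=G$ and $G_{\rm aut}=\pm G_{\rm mon}$.
\end{theorem}

\begin{proof}
By proposition \ref{prop:mon} and theorem \ref{thm:aut}, it suffices to show that $T_\nu\in G$ for all $\nu\in\Na$. If $g=0$, the intersection form on $C$ vanishes and $T_\nu=1$. Otherwise apply proposition \ref{prop:cong} to the transvection of $W$ in $\nu$, using proposition \ref{prop:vanishing}.
\end{proof}

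\begin{theorem}\label{thm:main}
Let $\Delta$ be a lattice polygon that is not exceptional, and let $\Sigma_\pm$ be regular triangulations of $\Delta$ with vertices in $\Aa$. For a linear map $F:K_0(\PP_{\Sigma_-},\CC)\to K_0(\PP_{\Sigma_+},\CC)$, the following are equivalent.

i) $F$ is induced by an equivalence ${\rm D}^b(\PP_{\Sigma_-})\to{\rm D}^b(\PP_{\Sigma_+})$ over $R$.

ii) There is a path in $\Ua$ from $U_{\Sigma_+}$ to $U_{\Sigma_-}$ along which $MS_{\Sigma_+}$ continues analytically to $\pm MS_{\Sigma_-}\circ F^\vee$.
\end{theorem}

\begin{proof}
Join $\Sigma_+$ and $\Sigma_-$ to our triangulation $\Sigma$ by edges of the secondary polytope. Each edge gives an equivalence over $R$ \cite{Ka}. By theorem 5.4 of \cite{BH}, its action on $K$--theory satisfies $ii)$. Both conditions are preserved by composition with these maps and their inverses. So we may assume that $\Sigma_+=\Sigma_-=\Sigma$.

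The Euler form identifies $K_0(X)^\vee$ with $V$. Under this identification, the transpose of the action of an autoequivalence on $K_0(X)$ is the action of its inverse on $V$. Thus $i)$ says that $F^\vee\in G_{\rm aut}$, and $ii)$ says that $F^\vee\in\pm G_{\rm mon}$. These are equivalent by theorem \ref{thm:groups}.
\end{proof}

\begin{remark}
The proofs also describe the group. For instance, suppose that $\Aa^\circ$ meets all four parity classes. Then $G^\circ$ consists exactly of the restrictions to $V$ of the elements of $\Ga$ that preserve $q$.
\end{remark}

\begin{remark}
For an exceptional polygon the Euler form on $V$ is divisible by $2$ or $3$. No two classes then have pairing $1$, and Janssen's theorem does not apply. We do not know whether $i)$ implies $ii)$ for these polygons.
\end{remark}

\section{Appendices}

\subsection{Groups generated by transvections}
A \emph{vanishing lattice} over $\ZZ$ or $\FF_2$ is a free module $V$ of finite rank with an alternating form and a spanning set $\Sa$. The set $\Sa$ must be a single orbit of the group generated by the $T_s$, $s\in\Sa$, and must contain two elements with pairing $1$. If $\langle a,b\rangle=\pm1$, then $T_a$ and $T_b$ generate $SL_2$ on the span of $a$ and $b$. So a spanning set that is closed under its transvections, and is a connected graph with at least one edge, defines a vanishing lattice.

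\begin{theorem}[Janssen]\label{thm:janssen}
Let $(V,\Sa)$ be a vanishing lattice.

i) Over $\ZZ$, the group generated by the $T_s$ contains every isometry $\gamma$ with the following property: for each $x\in V^\vee$ there is $b\in V$ with $x\circ(\gamma-1)=\langle2b,-\rangle$.

ii) Over $\FF_2$, suppose that a quadratic refinement $q$ of the form equals $1$ on $\Sa$. Then either $\Sa$ consists of all vectors outside the radical with $q=1$, or one can label the elements of $\Sa$ by two-element sets so that $\langle s,s'\rangle$ is the size of the intersection of the labels modulo $2$.
\end{theorem}

Part $i)$ is theorem 2.5 of \cite{Ja}. Part $ii)$ is read off from the classification over $\FF_2$ in \cite{Ja}, which is recalled in \cite{Bar}. The first alternative covers the symplectic and orthogonal types. The second covers the types $A^{ev}$, $A^{odd}$ and $A'$.

\begin{lemma}\label{lem:mod2}
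Let $(\bar W,q)$ be a nondegenerate quadratic space over $\FF_2$, and $\bar V$ a subspace on which the bilinear form has rank at least $6$. Every isometry $\gamma$ with $(\gamma-1)\bar W\subset\bar V$ is a product of transvections $T_x$, where $x\in\bar V$ lies outside the radical of $\bar V$ and $q(x)=1$.
\end{lemma}

\begin{proof}
We first allow radical vectors. For $x=\gamma w+w$ we have $q(x)=\langle w,x\rangle$. If this equals $1$ for some $w$, then $T_x\gamma$ fixes $w$ and all the fixed vectors of $\gamma$. By induction we may therefore assume that $q$ vanishes on the image $I$ of $\gamma-1$.

Then $\gamma-1$ is an alternating tensor in $I\otimes I$, so $\gamma$ is a product of maps $1+u\otimes u'+u'\otimes u$ with $u,u'\in I$. The form is nonzero on the orthogonal complement of $u,u'$ in $\bar V$, so this complement contains a vector $c$ with $q(c)=1$. The map in question equals $T_cT_{c+u}T_{c+u'}T_{c+u+u'}$.

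Now let $x$ be radical with $q(x)=1$. Choose an isotropic subspace $U\subset\bar V$ of dimension $3$ that meets the radical trivially. Adding $x$ to some of its basis vectors, we arrange that $q|_U=0$. Then $\sum_{u\in U}(x+u)\otimes(x+u)=0$, so $T_x$ is the product of the seven transvections $T_{x+u}$ with $u\neq0$.
\end{proof}

\subsection{Groups generated by reflections}
As before, two vectors are joined when their pairing is $\pm1$.

\begin{lemma}\label{lem:refl}
Let $\Lambda$ be a positive semidefinite lattice spanned by a set $\Psi$ of vectors of norm $2$ that is closed under its reflections. Assume that every component of $\Psi$ has an edge.

i) If $\Psi$ is connected, it contains every vector of norm $2$ in $\Lambda$.

Suppose further that $\Lambda$ is a primitive sublattice of an even unimodular lattice $W$, and that $\gamma$ is an isometry of $W$ with $(\gamma-1)W\subset\Lambda$. Then $\gamma$ is a product of reflections in $\Psi$ in each of the following cases:

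ii) $\Psi$ is connected;

iii) $\Psi$ has two orthogonal components, and $\Lambda$ is definite and not unimodular.
\end{lemma}

\begin{proof}
Let $\Lambda_0$ be the radical and $Q=\Lambda/\Lambda_0$. The image of $\Psi$ is an ADE root system with root lattice $Q$, so it is the set of all vectors of norm $2$ in $Q$.

$i)$ Lifting a base to $\Psi$ splits $\Lambda$ as $Q\oplus\Lambda_0$. The Weyl group is transitive on the roots, so the set $\{r\in\Lambda_0:\alpha+r\in\Psi\}$ does not depend on the root $\alpha$. It is closed under negation. It is closed under addition because there are roots with pairing $-1$. It spans $\Lambda_0$, and so it equals $\Lambda_0$.

For the other parts, note that $\gamma$ is the identity on $\Lambda^\perp\supset\Lambda_0$. Every element of $Q^\vee$ is represented by a vector of $W$, so $\gamma$ acts trivially on $Q^\vee/Q$. The diagram automorphisms of an irreducible root lattice act faithfully on its discriminant group. In case $iii)$, $\gamma$ cannot exchange the components, since one of them has a nonzero discriminant group. So in both cases $\gamma$ acts on $Q$ through the Weyl group, and we may assume that it acts trivially. This proves $iii)$, where $\Lambda\oplus\Lambda^\perp$ has finite index in $W$.

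$ii)$ For $r\in\Lambda_0$ and $a\in\Lambda$, consider the Eichler transformation
$$
E_{r,a}(x)=x+(x,r)a-(x,a)r-\tfrac12(a,a)(x,r)r .
$$
It is trivial on $Q$, and $E_{r,a}E_{r,b}=E_{r,a+b}$. For $a\in\Psi$ it is the product of the reflections in $a$ and $a+r$. By $i)$, every $E_{r,a}$ is therefore a product of reflections in $\Psi$.

Choose a basis $r_i$ of $\Lambda_0$, and vectors $x_i\in W$ with $(x_i,r_k)=\delta_{ik}$. Suppose that $\gamma$ fixes $x_1,\ldots,x_{i-1}$, and write $\gamma x_i=x_i+a$. Then $a\in\Lambda$ is orthogonal to $x_1,\ldots,x_{i-1}$, and $2(x_i,a)+(a,a)=0$. Hence $E_{r_i,-a}\gamma$ fixes $x_1,\ldots,x_i$. So we may assume that $\gamma$ fixes every $x_i$.

For $a\in\Lambda$, the vector $\gamma a-a$ then lies in $\Lambda_0$ and is orthogonal to all the $x_i$, so it vanishes. Thus $\gamma$ fixes $\Lambda$, $\Lambda^\perp$ and the $x_i$. These span a sublattice of finite index in $W$, and so $\gamma=1$.
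\end{proof}

\begin{thebibliography}{HLOY}

\bibitem[AGIS]{AGIS} M. Abouzaid, S. Ganatra, H. Iritani, N. Sheridan, \emph{The Gamma and Strominger--Yau--Zaslow conjectures: a tropical approach to periods}, Geom. Topol. 24 (2020).

\bibitem[AL]{AL} R. Anno, T. Logvinenko, \emph{Spherical DG-functors}, J. Eur. Math. Soc. 19 (2017).

\bibitem[Bar]{Bar} D. Baraglia, \emph{Monodromy of the $SL(n)$ and $GL(n)$ Hitchin fibrations}, arXiv:1612.01583.

\bibitem[Bat]{Bat} V. Batyrev, \emph{Variations of the mixed Hodge structure of affine hypersurfaces in algebraic tori}, Duke Math. J. 69 (1993).

\bibitem[Be]{Be} A. Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. 1194, Springer, 1986.

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BCS]{BCS} L. Borisov, L. Chen, G. Smith, \emph{The orbifold Chow ring of toric Deligne--Mumford stacks}, J. Amer. Math. Soc. 18 (2005).

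\bibitem[BH]{BH} L. Borisov, R. P. Horja, \emph{Mellin--Barnes integrals as Fourier--Mukai transforms}, Adv. Math. 207 (2006).

\bibitem[BT]{BT} C. Brav, H. Thomas, \emph{Thin monodromy in $Sp(4)$}, arXiv:1210.0523.

\bibitem[CL]{CL} R. Cr\'etois, L. Lang, \emph{The vanishing cycles of curves in toric surfaces I, II}, arXiv:1701.00608, arXiv:1706.07252.

\bibitem[FLYZ]{FLYZ} B. Fang, C.-C. M. Liu, S. Yu, Z. Zong, \emph{Remodeling conjecture with descendants}, arXiv:2504.15696.

\bibitem[GKZ]{GKZ} I. Gelfand, M. Kapranov, A. Zelevinsky, \emph{Discriminants, resultants and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem[HLS]{HLS} D. Halpern-Leistner, S. Sam, \emph{Combinatorial constructions of derived equivalences}, J. Amer. Math. Soc. 33 (2020).

\bibitem[H1]{H1} R. P. Horja, \emph{Hypergeometric functions and mirror symmetry in toric varieties}, arXiv:math/9912109.

\bibitem[H2]{H2} R. P. Horja, \emph{Derived category automorphisms from mirror symmetry}, Duke Math. J. 127 (2005).

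\bibitem[HLOY]{HLOY} S. Hosono, B. Lian, K. Oguiso, S.-T. Yau, \emph{Autoequivalences of derived category of a K3 surface and monodromy transformations}, arXiv:math/0201047.

\bibitem[HMS]{HMS} D. Huybrechts, E. Macr\`i, P. Stellari, \emph{Derived equivalences of K3 surfaces and orientation}, Duke Math. J. 149 (2009).

\bibitem[IU]{IU} A. Ishii, H. Uehara, \emph{Autoequivalences of derived categories on the minimal resolutions of $A_n$--singularities on surfaces}, arXiv:math/0409151.

\bibitem[Ja]{Ja} W. A. M. Janssen, \emph{Skew-symmetric vanishing lattices and their monodromy groups}, Math. Ann. 266 (1983).

\bibitem[Jo]{Jo} D. Johnson, \emph{Spin structures and quadratic forms on surfaces}, J. London Math. Soc. 22 (1980).

\bibitem[Ka]{Ka} Y. Kawamata, \emph{Log crepant birational maps and derived categories}, J. Math. Sci. Univ. Tokyo 12 (2005).

\bibitem[Kh]{Kh} A. Khovanskii, \emph{Newton polyhedra and the genus of complete intersections}, Funct. Anal. Appl. 12 (1978).

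\bibitem[KM]{KM} Y. Konishi, S. Minabe, \emph{Local B-model and mixed Hodge structure}, arXiv:0907.4108.

\bibitem[Mi]{Mi} G. Mikhalkin, \emph{Decomposition into pairs-of-pants for complex algebraic hypersurfaces}, Topology 43 (2004).

\bibitem[Sa]{Sa} N. Salter, \emph{Monodromy and vanishing cycles in toric surfaces}, arXiv:1710.08042.

\bibitem[ST]{ST} P. Seidel, R. Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. 108 (2001).

\bibitem[\v{S}V]{SV} \v{S}. \v{S}penko, M. Van den Bergh, \emph{Perverse schobers and GKZ systems}, arXiv:2007.04924.

\bibitem[St]{St} J. Stienstra, \emph{Resonant hypergeometric systems and mirror symmetry}, arXiv:alg-geom/9711002.

\bibitem[To]{To} B. To\"en, \emph{The homotopy theory of dg-categories and derived Morita theory}, Invent. Math. 167 (2007).

\end{thebibliography}

\end{document}
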